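\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{assump}[thm]{Assumption}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\uL}{\underline{L}}
\newcommand{\us}{\underline{\sigma}}
\newcommand{\os}{\overline{\sigma}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Global uniqueness and full mean-field convergence for\\ heterogeneous contagious McKean--Vlasov systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the heterogeneous contagious McKean--Vlasov system of Feinstein and S{\o}jmark with interactions of arbitrary strength. We show that exactly one solution obeys their cascade condition, that it is adapted to the common noise, and that the whole sequence of particle systems converges to it in probability, through all blow-ups. With common noise, no further hypothesis is needed. Without common noise, we require the time weight in the feedback to be Lipschitz, and we show that no H\"older exponent below one suffices for convergence. For i.i.d.\ data we obtain the rate $n^{-1/2}$.
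\end{abstract}

\section{Introduction}

We consider a continuum of diffusing particles on the positive half-line, in which the absorption of mass at the origin pushes the survivors downwards. Each particle has a type $\theta\in\Theta$, which determines its impact on the others and its exposure to them. The model was introduced by Feinstein and S{\o}jmark \cite{FS} as the mean-field limit of an interbank network. It reads
\begin{equation}\label{MV}
\begin{cases}
\displaystyle dX_\theta(t)=b_\theta(t)dt+\sigma_\theta(t)\,d\bigl(\rho B_0+\sqrt{1-\rho^2}B_\theta\bigr)(t)-dF\Bigl(\int_0^t g_\theta\,d\bL_\theta\Bigr),\\[8pt]
\displaystyle \bL_\theta(t)=\int_\Theta\kappa(\hat\theta,\theta)\,\PP(\tau_{\hat\theta}\le t\mid\mathcal G)\,d\varpi(\hat\theta),\qquad \tau_\theta=\inf\{t\ge0:X_\theta(t)\le0\},
\end{cases}
\end{equation}
with $\bL(0)=0$. Here $B_0$ and $B_\theta$ are Brownian motions, $\mathcal G\supseteq\sigma(B_0)$, and $\mathcal G$, $B_\theta$, $X_\theta(0)$ are independent. A solution is \emph{strong} if $\mathcal G=\sigma(B_0)$. Larger $\sigma$-algebras accommodate the \emph{relaxed} solutions of \cite{FS}.

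When the feedback is strong, $\bL$ jumps, and \eqref{MV} does not determine the jumps. The main result of \cite{FS}, Theorem 2.6 there, says that the finite particle systems have subsequential limits in law and that each limit is a relaxed solution. Global uniqueness and full convergence are obtained under a smallness condition that excludes jumps. That paper also proposes a \emph{cascade condition} to select the jumps, and it leaves three questions open. Do the limit points satisfy this condition? Do solutions satisfying it exist beyond their first jump? Are they unique?

We answer all three questions positively when $\rho>0$, and also when $\rho=0$ and $g$ is Lipschitz in time. If $\rho=0$ and $g$ is only H\"older continuous, the first answer can be negative.

\subsection{Structural conditions}

\begin{assump}[Types and coefficients]\label{A1}
The space $\Theta$ is compact metric, $\varpi$ is a probability measure on it, $\kappa\ge0$ is continuous, and $\rho\in[0,1)$. The function $F$ is Lipschitz and non-decreasing with $F(0)=0$. The functions $b,\sigma,g$ are continuous on $\Theta\times[0,\infty)$, each $g_\theta$ is non-negative and non-increasing, and $0<\us\le\sigma\le\os$. For some $\beta\in(1/2,1)$, the $\sigma_\theta$ are $\beta$-H\"older on compacts, uniformly in $\theta$.
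\end{assump}

\begin{assump}[Initial densities]\label{A2}
Each $X_\theta(0)$ has a density $V_0(\cdot|\theta)$ on $(0,\infty)$, jointly measurable in $(x,\theta)$. There is a bounded non-decreasing function $\omega$ with $\omega(0+)=0$ and $V_0(x|\theta)\le\omega(x)$.
\end{assump}

These assumptions are in force throughout. They cover the setting of \cite[Theorem 2.6]{FS}. There $\theta=(u,v,\bar u,\bar v)$ lists the two indexing vectors and their empirical means, $\Theta$ is the closure of the set of types that occur, $\kappa(\hat\theta,\theta)=\hat u\cdot v$, and $\omega$ vanishes like a power at zero. A finite horizon is handled by freezing the coefficients. Our one additional hypothesis is
\begin{equation}\tag{H}\label{H}
\rho>0,\quad\text{or the $g_\theta$ are Lipschitz on compacts, uniformly in $\theta$.}
\end{equation}

\subsection{Related literature}

With one type, $b=\rho=0$, $\sigma=g=1$ and linear $F$, the system \eqref{MV} is the supercooled Stefan problem, and the cascade condition is the physical jump condition of \cite{DIRT}. Global uniqueness for this problem was proved by Delarue, Nadtochiy and Shkolnikov \cite{DNS}, and for more general initial data by Munoz \cite{Mun}. The latter result allows initial data outside Assumption \ref{A2}. Both proofs use a fine analysis of the density and its changes of monotonicity. Cuchiero, Rigger and Svaluto-Ferro \cite{CRS} constructed the minimal solution and proved convergence of the particle system to it after small shifts of the initial data. Baker \cite{Bak} showed that uniqueness is equivalent to continuity of the minimal solution in the initial data. Blore, Flynn and Hambly \cite{BFH} obtained the rate $n^{-1/2}$ under weak feedback, where there are no jumps.

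For one type with common noise, limit points are physical relaxed solutions \cite{LS21}, and the minimal solution is strong and physical \cite{HPRRS,LS24}. Uniqueness is known under weak feedback \cite{LS20}, and the general case is left open in \cite{LS24}. Existence for finitely many types is proved in \cite{NS}. We know of no earlier global uniqueness result that allows blow-ups together with common noise or several types, and of no earlier rate for the particle system through blow-ups.

\subsection{Summary of the main ideas}

Following \cite{CRS}, let $\uL^\delta$ be the minimal solution when all particles start closer to the origin by $\delta$. Comparison arguments trap both the cascade solutions and the particle systems between $\uL^0$ and $\uL^\delta$. The real task is to show that this gap closes as $\delta\downarrow0$. We prove that it is of order $\delta$.

If $\rho>0$, we dominate the shift by a drift added to $B_0$. The loss is monotone in this drift, and Gaussian averaging turns monotonicity into Lipschitz continuity.

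If $\rho=0$, we compensate for the shift by a delay. A boundary that advances more slowly absorbs more mass by the time it reaches a given position. We quantify this gain using an inf-convolution of the distribution function, a device borrowed from viscosity solutions \cite{CIL}. The total delay needed is $O(\delta)$, however fast the boundary moves.

\section{Well-posedness and mean-field convergence}

Inequalities between functions of the type are understood to hold for every $\theta$.

\subsection{The cascade condition}

Given a solution $\bL$ and $t>0$, put $I_\theta=\int_{[0,t)}g_\theta\,d\bL_\theta$. For non-negative $d\in C(\Theta)$, let
\[
\Xi(d)_\theta=\int_\Theta\kappa(\hat\theta,\theta)\,\PP\Bigl(\tau_{\hat\theta}\ge t,\ X_{\hat\theta}(t-)\le F\bigl(I_{\hat\theta}+g_{\hat\theta}(t)d_{\hat\theta}\bigr)-F(I_{\hat\theta})\,\Big|\,\mathcal G\Bigr)d\varpi(\hat\theta).
\]
This is the loss that would be caused by a shock $d$ at time $t$. Set
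\[
d^{0,\eps}=0,\qquad d^{m+1,\eps}=\Xi(\eps+d^{m,\eps}),\qquad J(t)=\lim_{\eps\downarrow0}\lim_{m\to\infty}d^{m,\eps},
\]
where both limits are monotone. The cascade condition of \cite{FS} is
\begin{equation}\label{cascade}
\Delta\bL(t)=J(t)\quad\text{for all }t>0,\text{ almost surely.}
\end{equation}

\subsection{The finite particle system}

For each $n$, take types $\theta^i$ and starting points $X_i(0)>0$, $i\le n$, which may depend on $n$ and are independent of the independent Brownian motions $B_0,B_1,\dots$. We assume that
\begin{equation}\label{init}
\frac1n\sum_{i=1}^n\delta_{(\theta^i,X_i(0))}\longrightarrow V_0(x|\theta)\,dx\,d\varpi(\theta)\quad\text{weakly, in probability.}
\end{equation}
Particle $i$ follows the first line of \eqref{MV} with type $\theta^i$, noise $B_i$, and loss
\[
\bL^n_\theta(t)=\frac1n\sum_{j=1}^n\kappa(\theta^j,\theta)\mathbf 1_{\{\tau_j\le t\}}.
\]
Simultaneous absorptions are resolved by the discrete cascade of \cite{FS}. A particle that reaches zero is absorbed and its loss is applied. All survivors now at or below zero are absorbed, and this is repeated until it stops. In \cite{FS} a particle does not feel its own loss. This changes $X_i$ by $O(1/n)$, and only from time $\tau_i$ on, so it is immaterial here.

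Let $\mathbf P^n=\frac1n\sum_i\delta_{(\theta^i,X_i)}$, a random measure on $\Theta\times D[0,\infty)$, where $D[0,\infty)$ has the M1 topology.

\subsection{Main results}

\begin{thm}[Global uniqueness and full convergence]\label{main}
Assume \eqref{H}.
\begin{enumerate}
\item[(i)] There is a strong solution $\uL$ of \eqref{MV} on $[0,\infty)$ which satisfies \eqref{cascade} and lies below every other solution. Any solution, strong or relaxed, with $\Delta\bL(t)\le J(t)$ for all $t>0$ equals $\uL$ almost surely.
\item[(ii)] Let $X_\theta$ be the corresponding particles. Along the whole sequence,
\[
\mathbf P^n\longrightarrow\PP(X_\theta\in d\eta\mid B_0)\,d\varpi(\theta)\quad\text{weakly, in probability.}
\]
\end{enumerate}
\end{thm}

\begin{thm}[Rate of convergence]\label{rate}
Assume \eqref{H}. Suppose that the pairs $(\theta^i,X_i(0))$ are i.i.d.\ with the limit law in \eqref{init}, and that $\kappa(\hat\theta,\theta)=u(\hat\theta)\cdot v(\theta)$ with $u,v:\Theta\to\mathbb R^k$ continuous. For each $T$ there are $C,c>0$ such that the following holds.
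\begin{enumerate}
\item[(a)] If $\rho>0$, then $\E|\bL^n_\theta(t)-\uL_\theta(t)|\le Cn^{-1/2}$ for all $t\le T$ and all $\theta$.
\item[(b)] If $\rho=0$ and $r>0$, then with probability at least $1-Ce^{-cnr^2}$,
\[
\uL(t-r)-r\le\bL^n(t)\le\uL(t+r)+r\quad\text{for all }t\le T,
\]
where $\uL=0$ at negative times.
\end{enumerate}
\end{thm}

The order $n^{-1/2}$ cannot be improved, as the case $F=0$ shows.

\begin{thm}[Failure for H\"older weights]\label{counter}
For every $\gamma\in(0,1)$ there is a system with one type, $\rho=0$ and $\gamma$-H\"older $g$, which satisfies the assumptions of \cite[Theorem 2.6]{FS} and has the following properties. The losses $\bL^n(t)$ fail to converge in law for all $t$ in some interval, and a subsequence of $(\mathbf P^n)$ converges to a solution that violates \eqref{cascade}.
\end{thm}

\section{Minimal solutions and their jumps}\label{sec:min}

Fix $K\ge1$ bounding $\kappa$, $\omega$ and $\|F\|_{\rm Lip}\,g_\theta(0)$. Constants $C,c$ may depend on a horizon $T$, on $K,\omega,\rho$, and on the bounds for the coefficients. They have no other dependence on $V_0$.

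Fix $\alpha\in(1/3,1/2)$ with $\alpha+\beta>1$. We condition on $B_0=w$, a locally $\alpha$-H\"older path, and write $\|w\|$ for its $\alpha$-H\"older seminorm on $[0,1]$. In this section, $\E$ integrates only the idiosyncratic noise. Put
\[
y_\theta(t)=\int_0^tb_\theta\,ds+\rho\int_0^t\sigma_\theta\,dw,\qquad Z_\theta(t)=\sqrt{1-\rho^2}\int_0^t\sigma_\theta\,dB_\theta,
\]
using the Young integral in $y$. By interpolation, $\theta\mapsto\sigma_\theta$ is continuous in every H\"older norm of order below $\beta$, so $y$ is jointly continuous. For $R_\theta(t)=\sup_{s\le t}|y_\theta(s)+Z_\theta(s)|$, the inequalities of Young and Doob give
\begin{equation}\label{R}
\sup_\theta\E R_\theta(t)\le C(1+\rho\|w\|)\,t^{1/3},\qquad t\le1.
\end{equation}

Let $\mathcal M$ be the set of non-negative, non-decreasing c\`adl\`ag paths $L$ in $C(\Theta)$, with $L(0-)=0$. Let $U_\theta$ be the distribution function of $X_\theta(0)$. For $L\in\mathcal M$ and $\delta\in\mathbb R$, define
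\begin{align*}
\ell_\theta[L](t)&=F\Bigl(\int_{[0,t]}g_\theta\,dL_\theta\Bigr)=F\Bigl(g_\theta(t)L_\theta(t)+\int_0^tL_\theta\,d(-g_\theta)\Bigr),\\
M_\theta[L](t)&=\sup_{s\le t}\bigl(\ell_\theta[L](s)-y_\theta(s)-Z_\theta(s)\bigr),\\
\Gamma^\delta[L]_\theta(t)&=\int_\Theta\kappa(\hat\theta,\theta)\,\E\, U_{\hat\theta}\bigl(M_{\hat\theta}[L](t)+\delta\bigr)d\varpi(\hat\theta),\qquad\Gamma=\Gamma^0.
\end{align*}
Then $\Gamma^\delta[L]\in\mathcal M$. It is bounded by $K$ and inherits the modulus of continuity of $\kappa$ in $\theta$. Since particles only jump downwards, $\{\tau_\theta\le t\}=\{X_\theta(0)\le M_\theta[\bL](t)\}$. Thus \eqref{MV} says, for any $\mathcal G$, that $\bL=\Gamma[\bL]$ and $\bL(0)=0$ almost surely.

Let $\eta\ge0$. The second formula for $\ell$ shows that if $L\le L'+\eta$ on $[0,t]$, then
\begin{equation}\label{mono}
\ell[L]\le\ell[L']+K\eta\quad\text{and}\quad\Gamma^\delta[L]\le\Gamma^{\delta+K\eta}[L']\quad\text{on }[0,t].
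\end{equation}
Since $U_\theta$ is $K$-Lipschitz, we also have
\begin{equation}\label{lip}
0\le\Gamma^{\delta+\eta}[L]-\Gamma^\delta[L]\le K^2\eta.
\end{equation}

The following construction is that of \cite{CRS}. Put $L^{\delta,0}=0$ and $L^{\delta,m+1}=\Gamma^\delta[L^{\delta,m}]$. These iterates are continuous in time and increase with $m$ to some $L^{\delta,\infty}$. Define $\uL^\delta(t)=L^{\delta,\infty}(t+)$ and $\uL=\uL^0$.

\begin{lem}[Minimal solutions]\label{minimal}
We have $\uL^\delta=\Gamma^\delta[\uL^\delta]$. If $L\in\mathcal M$ satisfies $\Gamma^\delta[L]\le L$ on $[0,t)$, then $\uL^\delta\le L$ on $[0,t)$.
\end{lem}

\begin{proof}
Monotone convergence gives $L^{\delta,\infty}=\Gamma^\delta[L^{\delta,\infty}]$, with $\ell$ given by its second formula. The right limit of $M[L^{\delta,\infty}]$ is $M[\uL^\delta]$, which proves the first claim. For the second, induction gives $L^{\delta,m}\le L$ on $[0,t)$, and we take right limits.
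\end{proof}

By construction, $\uL^\delta$ is non-decreasing in $\delta$ and adapted to the right-continuous filtration of $B_0$. For a short time, the weak feedback argument of \cite{LS20} applies.

\begin{lem}[Initial layer]\label{layer}
We have $\uL(0)=0$. There are constants $\delta_0>0$ and $c\in(0,1/2)$ such that, with $t_1=c(1+\rho\|w\|)^{-3}$,
\[
\uL^\delta\le\uL+\delta\quad\text{on }[0,t_1],\qquad 0<\delta\le\delta_0.
\]
\end{lem}

\begin{proof}
Choose $\delta_0$ with $4K^2\omega(4K\delta_0)\le1$. For a constant $\eta\in(0,\delta_0]$,
\[
\Gamma[\eta](t)\le K\sup_\theta\E\, U_\theta\bigl(K\eta+R_\theta(t)\bigr)\le\eta/4+K^2\sup_\theta\E R_\theta(t).
\]
By Lemma \ref{minimal}, $\uL\le\eta$ near time zero, so $\uL(0)=0$. By \eqref{R}, we can choose $c$ such that $\E R_\theta(2t_1)\le\delta_0/(4K^2)$ for all $\theta$. Then $\uL\le\delta_0$ on $[0,2t_1)$. On this interval,
\[
\Gamma^\delta[\uL+\delta]\le\Gamma^{2K\delta}[\uL]\le\uL+2K^2\delta\sup_\theta\E\,\omega\bigl(3K\delta_0+R_\theta(2t_1)\bigr).
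\]
By Markov's inequality, the expectation is at most $\omega(4K\delta_0)+\E R_\theta(2t_1)/\delta_0\le1/(2K^2)$. Lemma \ref{minimal} now applies to $\uL+\delta$.
\end{proof}

For one type, part (a) of the next lemma has a counterpart in \cite{LS24}.

\begin{lem}[Cascade bounds]\label{casc}
\leavevmode
\begin{enumerate}
\item[(a)] The minimal solution satisfies $\Delta\uL(t)\le J(t)$ for all $t>0$.
\item[(b)] Let $L=\Gamma[L]$, $L(0)=0$, and $\Delta L(t)\le J(t)$ for all $t>0$, with $J$ computed from $L$. Then $L(t)\le L(t-)+J(t)\le\uL^\delta(t)$ for all $t>0$ and $\delta>0$.
\end{enumerate}
\end{lem}

\begin{proof}
For a solution $L$, let $L^{[t,d]}$ equal $L$ on $[0,t)$ and $L(t-)+d$ on $[t,\infty)$. The definition of $\Xi$ gives
\begin{equation}\label{xi}
\Gamma[L^{[t,d]}](t)=L(t-)+\Xi(d).
\end{equation}

(a) The limit $d^\eps=\lim_md^{m,\eps}$ is uniform in $\theta$ by equicontinuity, so $d^\eps=\Xi(\eps+d^\eps)$. Put $L'=\uL^{[t,\eps+d^\eps]}$. Then $\Gamma[L']=L'$ on $[0,t)$, and $\Gamma[L'](t)=L'(t)-\eps$ by \eqref{xi}. By right-continuity, $\Gamma[L']\le L'$ slightly beyond $t$. Lemma \ref{minimal} gives $\Delta\uL(t)\le\eps+d^\eps$. Let $\eps\downarrow0$.

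(b) Suppose $L\le\uL^\delta$ on $[0,t)$, and let $\eps\le\delta/K$. If $L(t-)+d\le\uL^\delta(t)$, then $L^{[t,\eps+d]}\le\uL^\delta+\eps$ on $[0,t]$. By \eqref{xi} and \eqref{mono},
\[
L(t-)+\Xi(\eps+d)\le\Gamma^\delta[\uL^\delta](t)=\uL^\delta(t).
\]
Iterating from $d=0$ gives $L(t)\le L(t-)+J(t)\le\uL^\delta(t)$.

Next suppose $L\le\uL^\delta$ on $[0,t]$, as is true for $t=0$. By right-continuity, $L\le\uL^\delta+\delta/K$ on a longer interval. There $L=\Gamma[L]\le\Gamma^\delta[\uL^\delta]=\uL^\delta$. The two steps together show that $L\le\uL^\delta$ at all times, and the first step then gives the claim.
\end{proof}

The next proposition is the central estimate. It is proved in Sections \ref{sec:common} and \ref{sec:idio}.

\begin{prop}[Lipschitz stability]\label{stab}
Assume \eqref{H} and fix $T$. There is $C$ such that, for all $\delta>0$, $t\le T$ and $\theta\in\Theta$:
\begin{enumerate}
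\item[(a)] if $\rho>0$, then $\E[\uL^\delta_\theta(t)-\uL_\theta(t)]\le C\delta$, the expectation being over $B_0$;
\item[(b)] if $\rho=0$, then $\uL^\delta_\theta(t)\le\uL_\theta(t+C\delta)+C\delta$.
\end{enumerate}
\end{prop}

As losses are bounded by $K$, it suffices to prove this for small $\delta$.

\begin{proof}[Proof of Theorem \ref{main}(i)]
By Proposition \ref{stab}, almost surely $\uL^\delta_\theta(t)\downarrow\uL_\theta(t)$ as $\delta\downarrow0$ for a countable dense set of pairs $(\theta,t)$. We use equicontinuity in $\theta$, monotonicity in $t$ and the right-continuity of $\uL$ to conclude that, almost surely,
\begin{equation}\label{close}
\uL^\delta(t)\downarrow\uL(t)\quad\text{in }C(\Theta),\text{ for every }t\ge0.
\end{equation}
Lemmas \ref{minimal} and \ref{layer} show that $\uL$ is a strong solution and is minimal. Lemma \ref{casc}(a) gives $\Delta\uL\le J$. Lemma \ref{casc}(b) and \eqref{close} give $J\le\Delta\uL$. Any solution with $\Delta\bL\le J$ satisfies $\uL\le\bL\le\uL^\delta$ for all $\delta>0$, and so it equals $\uL$.
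\end{proof}

\section{The common noise system}\label{sec:common}

We prove Proposition \ref{stab}(a), and we display the dependence on $w$. Let $w^\eps(t)=w(t)-\eps t$. Replacing $w$ by $w^\eps$ lowers $y_\theta(t)$ by $\eps\rho\int_0^t\sigma_\theta\,ds\ge\eps\rho\us t$. In particular, $\uL[w^\eps]$ is non-decreasing in $\eps$.

Let $\delta\le\delta_0$, take $t_1=t_1(w)$ from Lemma \ref{layer}, and choose $\eps=4K^4\delta/(\rho\us t_1)$. Define
\[
L'=\uL^\delta[w]\ \text{ on }[0,t_1),\qquad L'=\uL[w^\eps]+2K^3\delta\ \text{ on }[t_1,\infty).
\]
By Lemma \ref{layer}, $L'\le\uL[w^\eps]+\delta$ on $[0,t_1)$, so $L'\in\mathcal M$. By \eqref{mono}, the quantity $\delta+\ell[L'](s)-\ell[\uL[w^\eps]](s)$ is at most $2K\delta$ for $s<t_1$. For $s\ge t_1$ it is at most $4K^4\delta\le\eps\rho\us s$. Therefore, using \eqref{lip},
\[
\Gamma_w^\delta[L']\le\Gamma_{w^\eps}^{2K\delta}\bigl[\uL[w^\eps]\bigr]\le\uL[w^\eps]+2K^3\delta .
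\]
Also $\Gamma^\delta_w[L']=L'$ on $[0,t_1)$. Hence $\Gamma_w^\delta[L']\le L'$ everywhere, and Lemma \ref{minimal} yields
\begin{equation}\label{tilt}
\uL^\delta[w]\le\uL[w^\eps]+2K^3\delta,\qquad\text{where }\eps\le C\delta(1+\|w\|)^3.
\end{equation}

On $[0,T+1]$ write $B_0(s)=\xi s+w'(s)$, where $\xi$ is a centred Gaussian with density $\varphi$, independent of the Brownian bridge $w'$. In \eqref{tilt} we then have $\eps\le D(1+|\xi|)^3$ with $D=C\delta(1+\|w'\|)^3$.

Fix $\theta$, $t\le T$ and $w'$, and let $\Phi(x)=\uL_\theta[s\mapsto xs+w'(s)](t)$. This function is non-increasing with values in $[0,K]$. Hence $\int_{\mathbb R}(\Phi(x-e)-\Phi(x))dx\le Ke$ for every $e>0$. Splitting according to $j\le|\xi|<j+1$, we obtain
\[
\E\bigl[\Phi\bigl(\xi-D(1+|\xi|)^3\bigr)-\Phi(\xi)\,\big|\,w'\bigr]\le\sum_{j\ge0}\varphi(j)\,KD\,(j+2)^3\le CD.
\]
Since $\E\|w'\|^3<\infty$, the claim follows from \eqref{tilt}.\qed

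\section{The idiosyncratic system beyond explosion}\label{sec:idio}

We now prove Proposition \ref{stab}(b). Here $\rho=0$, so $t_1$ is deterministic. Put $t_0=t_1/2$ and assume $T>t_1$.

\subsection{A delay compensates for a shift}

We first study one particle and a prescribed boundary. Let $\Lambda$ be smooth and non-decreasing on $[0,T]$, with $\Lambda(0)=0$ and $\Lambda(T)\le C$. No constant below depends on $\Lambda$ in any other way. Call $(f,\sigma,V_0)$ \emph{admissible} if
\begin{itemize}
\item $f$ is Lipschitz, $f(0)=0$ and $\dot f\le\dot\Lambda$;
\item $\sigma$ is continuous with values in $[\us,\os]$;
\item $V_0\le K$ is a sub-probability density on $(0,\infty)$.
\end{itemize}
Call the triple \emph{smooth} if moreover $f,\sigma$ are smooth and $V_0\in C_c^\infty(0,\infty)$. Write $\Sigma(t)=\int_0^t\sigma^2ds$ and $U(x)=\int_0^{x\vee0}V_0$. For a Brownian motion $W$ and a continuous non-decreasing clock $S$, let
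\[
P(f,S;t)=\E\,U\Bigl(\max_{s\le t}\bigl(f(s)-W(S(s))\bigr)\Bigr).
\]
This is the mass absorbed by time $t$. For a smooth triple and $S=\Sigma$, the density $V$ of the survivors, as a function of the distance to the boundary, solves
\begin{equation}\label{pde}
V_t=\tfrac12\sigma^2V_{xx}+\dot fV_x,\qquad V(t,0)=0,\qquad V(0,\cdot)=V_0 .
\end{equation}

One-sided derivative bounds also play a role in \cite{Mun}. What we need is an upper bound that is integrable in time and common to all admissible triples. We obtain it by reflection coupling \cite{LR}.

\begin{lem}[Gradient bounds]\label{grad}
There is a smooth function $A\ge0$ on $(0,T]$, determined by $\Lambda$, such that $\int_0^TA\,dt\le C$ and, for every smooth admissible triple,
\[
-Ct^{-1/2}\le V_x(t,x)\le A(t).
\]
\end{lem}

\begin{proof}
Let $Y(t)=\us W(t)-\Lambda(t)+\max_{s\le t}(\Lambda(s)-\us W(s))$ be the reflected process. By time reversal,
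\[
q(t,r):=\PP(Y(t)<r)=\PP\bigl(r+\Lambda(t)-\Lambda(t-s)+\us W(s)>0\text{ for all }s\le t\bigr).
\]
So $q$ is the bounded solution of \eqref{pde} with data $(\Lambda,\us,1)$, and it is smooth up to the boundary for $t>0$. Define $A(t)=Kq_r(t,0)$. Apply It\^o's formula to $\chi(Y)$, where $\chi(0)=0$ and $\chi'(y)=(1-y/r)^+$. As $\chi\ge0$ and $\dot\Lambda\ge0$, we get
\[
\frac{\us^2}{2r}\int_0^Tq(t,r)\,dt\le\E\max_{s\le T}\bigl(\Lambda(s)-\us W(s)\bigr)\le C.
\]
Fatou's lemma gives $\int_0^TA\,dt\le C$.

Fix $t$. By the Feynman--Kac formula, $V(t,x)=\E[V_0(\xi(t));\,\zeta>t]$, where
\[
d\xi(s)=\dot f(t-s)ds-\sigma(t-s)dW(s),\qquad\xi(0)=x,
\]
and $\zeta$ is the first zero of $\xi$. Let $\xi'$ start from $x+r$ and follow the same equation with $-W$ in place of $W$. Let the two processes coalesce if they meet before $\zeta$. Then $\xi'$ represents $V(t,x+r)$ in the same way.

If the processes coalesce before $t\wedge\zeta$, they contribute equally. Hence
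\[
V(t,x)-V(t,x+r)\le K\,\PP\Bigl(r+2\int_0^s\sigma(t-p)dW(p)>0\text{ for all }s\le t\Bigr)\le Crt^{-1/2}.
\]
Similarly, $V(t,x+r)-V(t,x)\le K\PP(E)$, where $E$ is the event that they do not coalesce before $t\wedge\zeta$ and that $\xi'$ stays positive on $[0,t]$. On $E$, for all $s\le t$,
\[
0<\xi'(s)-\xi(s\wedge\zeta)\le r+\Lambda(t)-\Lambda(t-s)+\mathcal N(s),\qquad \mathcal N(s)=\int_0^s(1+\mathbf 1_{\{p<\zeta\}})\sigma(t-p)dW(p).
\]
Write $\mathcal N=W'(\langle \mathcal N\rangle)$ for a Brownian motion $W'$. For each $p\le t$ there is $s\le p$ with $\langle \mathcal N\rangle(s)=\us^2p$. Since $\Lambda$ is non-decreasing, on $E$ we have $r+\Lambda(t)-\Lambda(t-p)+W'(\us^2p)>0$ for all $p\le t$. Thus $\PP(E)\le q(t,r)$. Divide by $r$ and let $r\downarrow0$.
\end{proof}

For $N\ge1$ and $\eps>0$, define a tolerance $h$ and a delay $a$ by
\begin{equation}\label{ha}
h(t)=\eps\exp\Bigl(N\int_{t_0}^{t\vee t_0}(1+A)\,ds\Bigr),\qquad a(t)=\frac{\os^2}{\us^2}\,\frac{h(t)-\eps}{\sqrt N}.
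\end{equation}
Note that $h(T)\le e^{CN}\eps$. In what follows, $C$ does not depend on $N$ or $\eps$.

\begin{lem}[Delay estimate]\label{delay}
There is $\eps_0(N)>0$ such that, for $\eps\le\eps_0(N)$, every admissible triple, every $\varsigma\in[\us^2,\os^2]$ and every $t\le T$,
\[
P\bigl(f-K(h-\eps),\,\Sigma+\varsigma a;\,t\bigr)\ge P(f,\Sigma;t)-\frac{C\,h(t)}{\sqrt N}.
\]
\end{lem}

\begin{proof}
Both sides are continuous under uniform convergence of $f$, $\sigma$ and $U$, and $h,a$ do not depend on the triple. So we may take the triple to be smooth. The two absorbed masses agree for $t\le t_0$, and we work on $[t_0,T]$.

Let $Q(t,x)=P(f,\Sigma;t)+\int_0^xV(t,z)dz$. By \eqref{pde},
\[
Q_t=\tfrac12\sigma^2Q_{xx}+\dot fQ_x,\qquad Q_x(t,0)=0 .
\]
Let $\tilde Q$ be the same function for the boundary $f-K(h-\eps)$ and the clock $\Sigma+\varsigma a$. It satisfies $\tilde Q(t_0,\cdot)=Q(t_0,\cdot)$, $\tilde Q_z(t,0)=0$ and $\mathcal D\tilde Q=0$, where
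\[
\mathcal D=\partial_t-\tfrac12(\sigma^2+\varsigma\dot a)\partial_{zz}-(\dot f-K\dot h)\partial_z .
\]
Put $\lambda=\sqrt N h$ and consider the inf-convolution
\[
\Psi(t,z)=\min_{x\ge0}\Bigl\{Q(t,x)+\frac{(z-x)^2}{2\lambda(t)}\Bigr\},\qquad z\ge0.
\]
Lemma \ref{grad} gives $V_x\ge-C$ for $t\ge t_0$. Choose $\eps_0(N)$ so that $1+\lambda V_x\ge1/2$. Then $x\mapsto x+\lambda V(t,x)$ is a diffeomorphism of $[0,\infty)$, and the minimiser is determined by $z=x+\lambda V(t,x)$. So $\Psi$ is smooth. With $Q$ and $V$ evaluated at the minimiser,
\[
\Psi_z=V,\qquad\Psi_{zz}=\frac{V_x}{1+\lambda V_x},\qquad\Psi_t=Q_t-\tfrac12\dot\lambda V^2 .
\]
In particular, $\Psi(t,0)=Q(t,0)$ and $\Psi_z(t,0)=0$. Substituting into $\mathcal D$, the terms in $\dot f$ cancel and we get
\[
\mathcal D\Psi=\frac{V_x\,(\sigma^2\lambda V_x-\varsigma\dot a)}{2(1+\lambda V_x)}+\dot h\Bigl(KV-\frac{\sqrt N}{2}V^2\Bigr).
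\]

The second term is at most $K^2\dot h/(2\sqrt N)$. For the first, \eqref{ha} gives
\[
\dot h/\sqrt N=\lambda(1+A),\qquad\dot a=(\os^2/\us^2)\,\lambda(1+A).
\]
If $V_x\ge0$, then $\sigma^2\lambda V_x\le\os^2\lambda A\le\varsigma\dot a$, so the first term is non-positive. If $-C\le V_x<0$, it is at most $C(\lambda+\dot a)\le C\dot h/\sqrt N$. Hence $\mathcal D\Psi\le C\dot h/\sqrt N$.

The bounded function $\tilde Q-\Psi+Ch/\sqrt N$ is therefore a supersolution for $\mathcal D$ with zero Neumann data. It is non-negative at $t_0$ because $\Psi\le Q$. By the maximum principle it stays non-negative. Evaluating at $z=0$ proves the lemma.
\end{proof}

\subsection{Proof of Proposition \ref{stab}(b)}

\emph{Step 1: a smooth approximate subsolution.} Fix $\delta\le\delta_0$ and $m\ge1$. The iterate $L^{\delta,m}$ is continuous and satisfies $L^{\delta,m}\le\Gamma^\delta[L^{\delta,m}]$. By Lemma \ref{layer}, $L^{\delta,m}(0)\le\delta$. By the form of $\Gamma^\delta$, the increments of every $L^{\delta,m}_\theta$ are dominated by those of one continuous non-decreasing function with values in $[0,K]$.

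Mollify $L^{\delta,m}$ and this function forward in time, and subtract their initial values. We obtain $L$ and $\Lambda_0$, smooth in time and vanishing at zero, with
\[
0\le\dot L_\theta\le\dot\Lambda_0,\qquad\Lambda_0\le K,\qquad|L-L^{\delta,m}|\le2\delta\quad\text{on }[0,T].
\]
Put $\eps=5K^3\delta$. By \eqref{mono}, \eqref{lip} and Lemma \ref{layer},
\begin{equation}\label{sub}
L\le\Gamma[L]+\eps\ \text{ on }[0,T],\qquad L\le\uL+\eps\ \text{ on }[0,t_1].
\end{equation}
Let $f_\theta(t)=\ell_\theta[L](t)-\int_0^tb_\theta\,ds$ and $\Lambda(t)=K\Lambda_0(t)+t\sup_{\Theta\times[0,T]}|b|$. Then $(f_\theta,\sigma_\theta,V_0(\cdot|\theta))$ is admissible for every $\theta$.

Define $h,a$ by \eqref{ha} and put $\phi(t)=t+a(t)$. We will choose $N$ independently of $\delta$ and $m$. We then take $\delta$ so small that $\eps\le\eps_0(N)$ and $a(T)\le1$. We claim that
\begin{equation}\label{claim}
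L(s)\le\uL(\phi(s))+h(s)
\end{equation}
for all $s\le T$. By \eqref{sub}, this holds on $[0,t_1]$. Suppose that it holds on $[0,t]$, with $t\in[t_1,T]$, and write $a_*=a(t)>0$. In Steps 2 and 3 we fix a type and drop it from the notation.

\medskip
\emph{Step 2: comparing the boundaries.} For $s\le t$, a change of variables gives
\[
\int_{[0,\phi(s)]}g\,d\uL=\int_{[0,s]}(g\circ\phi)\,d(\uL\circ\phi).
\]
Apply \eqref{mono} with the weight $g\circ\phi$, using \eqref{claim} and the monotonicity of $h$. Since $g$ is Lipschitz and $L\le K$,
\begin{equation}\label{bdry}
\ell[\uL](\phi(s))\ge F\Bigl(\int_0^sg\circ\phi\,dL\Bigr)-Kh(s)\ge\ell[L](s)-Kh(s)-Ca_* .
\end{equation}
This is the only use of the Lipschitz property of $g$.

\medskip
\emph{Step 3: comparing the clocks.} Set
\[
\varsigma=\frac1{a_*}\int_t^{t+a_*}\sigma^2dp,\qquad S=\Sigma+\varsigma a,\qquad S_*=S(t)=\Sigma(\phi(t)).
\]
For $s\le t$, the H\"older continuity of $\sigma$ gives
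\begin{align*}
\Sigma(\phi(s))-S(s)&=\int_0^{a(s)}\bigl(\sigma^2(s+p)-\sigma^2(t+p)\bigr)dp-\int_{a(s)}^{a_*}\bigl(\sigma^2(t+p)-\varsigma\bigr)dp\\
&\le Ca_*(t-s)^\beta+Ca_*^\beta\bigl(a_*-a(s)\bigr)\le Ca_*\bigl(S_*-S(s)\bigr)^\beta .
\end{align*}
The left side vanishes for $s\le t_0$, and $S(s)\ge\us^2t_0$ otherwise. So, for a constant $C_0$,
\[
\Sigma(\phi(s))\le\psi(S(s)),\qquad\psi(x):=\min\bigl\{S_*,\ x+C_0a_*x(S_*-x)^\beta\bigr\},\quad 0\le x\le S_*.
\]
The function $\psi$ equals $S_*$ on the terminal interval where $C_0a_*x(S_*-x)^{\beta-1}\ge1$, and $\psi'\ge1-\beta$ before that interval. In both regions, $|\psi'(x)-1|\le Ca_*(S_*-x)^{\beta-1}$.

The process $W\circ\psi$ has the law of $\int_0^\cdot\sqrt{\psi'}\,dW$. Since $\beta>1/2$, Doob's inequality gives
\begin{equation}\label{doob}
\E\max_{x\le S_*}\Bigl|\int_0^x\sqrt{\psi'}\,dW-W(x)\Bigr|\le2\Bigl(\int_0^{S_*}(\psi'-1)^2dx\Bigr)^{1/2}\le Ca_* .
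\end{equation}

Now let $r(s)=\Sigma^{-1}(\psi(S(s)))$. Then $\phi(s)\le r(s)\le\phi(t)$ and $r(s)-s\le Ca_*$. In $M[\uL](\phi(t))$, represent $Z$ as $W\circ\Sigma$ and restrict the supremum to the times $r(s)$, $s\le t$. By \eqref{bdry}, the monotonicity of $\ell[\uL]$ and the boundedness of $b$,
\[
M[\uL](\phi(t))\ge\max_{s\le t}\bigl(f(s)-Kh(s)-W(\psi(S(s)))\bigr)-Ca_* .
\]
We apply \eqref{doob} and the Lipschitz property of $U$, and then Lemma \ref{delay}:
\begin{align*}
\E\,U\bigl(M[\uL](\phi(t))\bigr)&\ge P\bigl(f-K(h-\eps),S;t\bigr)-C(a_*+\eps)\\
&\ge P(f,\Sigma;t)-C\bigl(a_*+\eps+h(t)/\sqrt N\bigr).
\end{align*}

\emph{Step 4: conclusion.} The last bound is uniform in the type. Integrating it against $\kappa(\cdot,\theta)\,d\varpi$ and using \eqref{sub}, we get
\[
L(t)\le\uL(\phi(t))+C\bigl(a_*+\eps+h(t)/\sqrt N\bigr).
\]
By \eqref{ha}, $a_*\le Ch(t)/\sqrt N$. As $t\ge2t_0$, we also have $\eps\le e^{-Nt_0}h(t)$. Fix $N$ so large that these bounds give
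\[
L(t)\le\uL(\phi(t))+h(t)/2 .
\]
The left side of \eqref{claim} is continuous in $C(\Theta)$ and the right side is non-decreasing. So \eqref{claim} extends beyond $t$ if $t<T$. For the same reason, if it holds on $[0,t)$, then it holds at $t$. This proves \eqref{claim} on $[0,T]$.

With $N$ fixed, $h(T)+a(T)\le C\delta$. Thus $L^{\delta,m}(t)\le\uL(t+C\delta)+C\delta$ on $[0,T]$, uniformly in $m$. Let $m\to\infty$ and take right limits. Since $T$ was arbitrary, the proof is complete.\qed

\section{Convergence of the particle system}\label{sec:conv}

Let $Z^j=\sqrt{1-\rho^2}\int_0^\cdot\sigma_{\theta^j}dB_j$. Let $M^j[L]$ be $M_{\theta^j}[L]$ with $Z^j$ in place of $Z_{\theta^j}$, and define
\[
\Gamma_n^\delta[L]_\theta(t)=\frac1n\sum_{j=1}^n\kappa(\theta^j,\theta)\mathbf 1_{\{X_j(0)\le M^j[L](t)+\delta\}},\qquad\Gamma_n=\Gamma_n^0 .
\]
This map satisfies \eqref{mono}, and $\bL^n=\Gamma_n[\bL^n]$. Moreover,
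\begin{equation}\label{least}
\Gamma_n[L]\le L\ \text{ on }[0,T]\quad\Longrightarrow\quad\bL^n\le L\ \text{ on }[0,T].
\end{equation}
To see this, list the particles in their order of absorption. Each one is absorbed under the loss generated by its predecessors alone. If that loss is at most $L$, then this particle and its predecessors are absorbed no later under $L$. Their total loss is then at most $\Gamma_n[L]\le L$, and \eqref{least} follows by induction.

We compare $\bL^n$ with barriers that are deterministic given $B_0$, as is done for one type in \cite{DT,BFH}.

\begin{lem}[Barriers]\label{barrier}
Let $0<2K\eta\le\delta$. On any interval $[0,T]$:
\begin{enumerate}
\item[(a)] if $|\Gamma_n^\delta[\uL^\delta]-\Gamma^\delta[\uL^\delta]|\le\eta$, then $\bL^n\le\uL^\delta+\eta$;
\item[(b)] if $|\Gamma_n^{-\delta}[L^{-\delta,m}]-\Gamma^{-\delta}[L^{-\delta,m}]|\le\eta$, then $\bL^n\ge L^{-\delta,m}-\eta$.
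\end{enumerate}
\end{lem}

\begin{proof}
For (a), note that $\Gamma_n[\uL^\delta+\eta]\le\Gamma_n^\delta[\uL^\delta]\le\uL^\delta+\eta$ and use \eqref{least}.

For (b), put $L=L^{-\delta,m}$. It is continuous, $L(0)=0$, and $L\le\Gamma^{-\delta}[L]$. If $L\le\bL^n+2\eta$ on $[0,t]$, then on that interval
\[
L\le\Gamma_n^{-\delta}[L]+\eta\le\Gamma_n[\bL^n]+\eta=\bL^n+\eta .
\]
Since $L$ is continuous and $\bL^n$ is non-decreasing, this bound propagates to all of $[0,T]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(ii)]
Let $\mu_n$ be the empirical measure of the triples $(\theta^j,X_j(0),Z^j)$. Given the types and starting points, the $Z^j$ are independent, with laws that depend continuously on $\theta^j$. A variance bound and \eqref{init} show that $\mu_n$ converges in probability to
\[
\mu=\PP(Z_\theta\in dz)\,V_0(x|\theta)\,dx\,d\varpi(\theta).
\]
It suffices to prove the theorem along subsequences on which this convergence is almost sure. We fix such a realisation, together with $w=B_0$.

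For $L\in\mathcal M$, both $M_\theta[L](t)$ and $M_\theta[L](t-)$ are continuous functions of $(\theta,z)$. Under $\mu$, the variable $x$ has a density given $(\theta,z)$. Hence $\Gamma_n^\delta[L]\to\Gamma^\delta[L]$ at every $t$ and every $t-$. By monotonicity in $t$ and equicontinuity in $\theta$, the convergence is uniform on $\Theta\times[0,T]$.

So Lemma \ref{barrier} applies for all large $n$. For fixed $m$, \eqref{mono} and \eqref{lip} show that $L^{-\delta,m}\to L^{0,m}$ uniformly as $\delta\downarrow0$. Also $L^{0,\infty}(t)\ge\uL(t-)$. Therefore, for every $\delta>0$ and $t\ge0$, uniformly in $\theta$,
\begin{equation}\label{sandwich}
\uL(t-)-o(1)\le\bL^n(t)\le\uL^\delta(t)+o(1).
\end{equation}
We have not used \eqref{H} so far. Under \eqref{H}, the convergence \eqref{close} gives $\bL^n(t)\to\uL(t)$ in $C(\Theta)$ at every continuity point $t$ of $\uL$, including $t=0$.

The measure $\mathbf P^n$ is the image of $\mu_n$ under $(\theta,x,z)\mapsto(\theta,\,x+y_\theta+z-\ell_\theta[\bL^n])$. Suppose $(\theta_n,x_n,z_n)\to(\theta,x,z)$. By the second formula for $\ell$, we have $\ell_{\theta_n}[\bL^n]\to\ell_\theta[\uL]$ at the continuity points of $\uL$. These functions are monotone, so they converge in M1. Adding locally uniformly convergent continuous paths preserves M1 convergence \cite[Sections 12.5 and 12.7]{Whitt}. The extended continuous mapping theorem completes the proof.
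\end{proof}

\begin{proof}[Proof of Theorem \ref{rate}]
Condition on $B_0$. For fixed $L$ and $\delta$, we can write
\[
\Gamma_n^\delta[L]_\theta(t)=v(\theta)\cdot\frac1n\sum_{j=1}^nu(\theta^j)\mathbf 1_{\{\zeta_j\le t\}}
\]
with i.i.d.\ pairs $(\theta^j,\zeta_j)$, and the mean of this expression is $\Gamma^\delta[L]_\theta(t)$. The expected uniform deviation from the mean is at most $Cn^{-1/2}$. This follows by symmetrising, ordering the $\zeta_j$, and applying Doob's inequality. By McDiarmid's inequality, the deviation exceeds $\eta$ with probability at most $Ce^{-cn\eta^2}$, uniformly in $L$, $\delta$ and $B_0$.

Apply Lemma \ref{barrier} on $[0,T+1]$ with $\eta=\delta/(2K)$. The events $\{\bL^n\ge L^{-\delta,m}-\eta\}$ decrease in $m$, so their intersection obeys the same probability bound. On the intersection we take right limits in time. Thus, with conditional probability at least $1-Ce^{-cn\delta^2}$,
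\begin{equation}\label{two}
\uL^{-\delta}-\delta\le\bL^n\le\uL^\delta+\delta\quad\text{on }[0,T].
\end{equation}
Now $\uL^{-\delta}$ is the minimal solution for the densities $V_0(x-\delta|\theta)$, which are also bounded by $\omega$. So Proposition \ref{stab} applies, with the same constant, to the pair $(\uL,\uL^{-\delta})$ as well as to $(\uL^\delta,\uL)$. This gives (b).

For (a), let $\delta_j=j/\sqrt n$ and split according to the first $j\ge1$ for which \eqref{two} holds with $\delta=\delta_j$. Then
\[
\E|\bL^n_\theta(t)-\uL_\theta(t)|\le C\sum_{j\ge1}e^{-c(j-1)^2}\,\E\bigl[\uL^{\delta_j}_\theta(t)-\uL_\theta^{-\delta_j}(t)+2\delta_j\bigr]\le Cn^{-1/2}.\qedhere
\]
\end{proof}

\section{Failure of convergence for H\"older weights}

We prove Theorem \ref{counter}. The idea is to make part of a cascade exactly critical, and then to let $g$ fall quickly enough to stop it. Take one type, $\kappa=\sigma=1$, $b=\rho=0$, and $X(0)$ uniform on $[1,2]$.

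\medskip
\emph{Step 1: a critical cascade.} Let $L^*$ be the minimal solution for $F(x)=4x$ and $g=1$. By \cite[Theorem 1.1]{HLS}, no solution is continuous for all time when the slope of $F$ exceeds $2\E X(0)$. So $L^*$ jumps at some time $t_*>0$, say from $l_0$ to $l_1=l_0+D$. Define
\[
G(x)=\PP\bigl(\tau\ge t_*,\,X(t_*-)\le x\bigr).
\]
Before $t_*$, the density of $X+4L^*$ on survival is a bounded solution of the heat equation to the right of $4l_0$. By interior regularity and the strong maximum principle, $G$ is smooth with $G'>0$ on $(0,\infty)$, and $G',G''$ are bounded on $[4D,\infty)$.

We have $G(4D)=D$. Also $G(4d)\ge d$ for all $d\in[0,D]$. Otherwise the cascade iterates would stay below some $d<D$ for small $\eps$, contradicting Lemma \ref{casc}(a).

Choose $e>0$ with $D+e<G(\infty)$. From now on use the coefficients
\[
F(x)=\begin{cases}4x,&x\le l_1,\\ 4l_0+G^{-1}\bigl((x\wedge(l_1+e))-l_0\bigr),&x>l_1,\end{cases}\qquad g(t)=\bigl(1-((t-t_*)^+)^\gamma\bigr)^+ .
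\]
Then $F$ is Lipschitz and non-decreasing, and $g$ is $\gamma$-H\"older and non-increasing. The iterates $L^{0,m}$ are unchanged on $[0,t_*]$, so the new minimal solution $\uL$ equals $L^*$ on $[0,t_*)$. At time $t_*$ we have $\Xi(d)\ge d\wedge(D+e)$ for all $d\ge0$. By Lemma \ref{casc},
\begin{equation}\label{big}
J(t_*)\ge D+e,\qquad\uL^\delta(t_*)\ge l_1+e\quad\text{for all }\delta>0 .
\end{equation}

\emph{Step 2: the minimal solution stops early.} Put $H(x)=G(4D+x)-D$ and $q=(1-\gamma)/3$. Let $L'=L^*$ on $[0,t_*]$, and for small $s>0$ let
\[
L'(t_*+s)=l_1+\int_0^s(1-r^\gamma)^{-1}\,d\bigl[H(r^q)\bigr].
\]
Then $\ell[L'](t_*+s)=4l_1+s^q$. By the Markov property,
\[
\Gamma[L'](t_*+s)=l_1+\E\, H\Bigl(\max_{r\le s}\bigl(r^q-W(r)\bigr)\Bigr).
\]
The maximum equals $s^q-W(s)+Y$ with $Y\ge0$. Since $s^q-r^q\ge qs^{q-1}(s-r)$, the variable $Y$ is stochastically dominated by an exponential variable with mean $s^{1-q}/(2q)$. Taylor's formula at $s^q$ and the inequality $H'(0)>0$ give, respectively,
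\[
\Gamma[L'](t_*+s)\le l_1+H(s^q)+Cs^{1-q},\qquad L'(t_*+s)\ge l_1+H(s^q)+cs^{\gamma+q}.
\]
Since $\gamma+q<1-q$, we have $\Gamma[L']\le L'$ slightly beyond $t_*$. Lemma \ref{minimal} gives $\uL(t_*)\le l_1$. By \eqref{big}, $\uL$ violates the cascade condition.

\medskip
\emph{Step 3: the particle systems.} Let $\xi_i$ be i.i.d.\ and uniform on $[1,2]$, and fix $\delta\in(0,1)$. We apply \eqref{sandwich} to shifted initial laws, with errors tending to zero in probability.
\begin{itemize}
\item If $X_i(0)=\xi_i+\delta$, then $\bL^n(t)\le\uL(t)+o(1)$ for all $t$.
\item If $X_i(0)=\xi_i-\delta$, then $\bL^n(t)\ge l_1+e-o(1)$ for all $t>t_*$, by \eqref{big}.
\end{itemize}
A diagonal argument over rational times gives $\delta_n\downarrow0$ such that, for $X_i(0)=\xi_i+(-1)^n\delta_n$, the first bound holds along even $n$ and the second along odd $n$. Monotonicity and the right-continuity of $\uL$ extend both bounds from rational to real times.

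These data satisfy \eqref{init}. They also have the form required in \cite{FS}: with $u^i=v^i=1$ we have $\bar u^i=1-1/n$, so $X_i(0)$ is a function of $(\bar u^i,\xi_i)$.

Since $\uL<l_1+e$ on an interval to the right of $t_*$, the losses $\bL^n(t)$ do not converge in law there. Along even $n$, the lower bound in \eqref{sandwich} shows that $\bL^n\to\uL$ at continuity points. As in Section \ref{sec:conv}, the measures $\mathbf P^n$ then converge along even $n$ to the solution with loss $\uL$.\qed

\section{Some remaining questions}

When $\rho=0$ and $g$ is not Lipschitz, Theorem \ref{counter} rules out a general convergence theorem. It does not decide whether solutions satisfying \eqref{cascade} exist or are unique in that case. We also do not treat initial densities that are critical at the origin, for which Lemma \ref{layer} is unavailable, or coefficients that depend on the position. Finally, Theorem \ref{rate} identifies the size of the fluctuations through a blow-up, but not their limiting law.

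\begin{thebibliography}{99}

\bibitem{Bak} G.~Baker. Sensitivity to initial data for physical and minimal solutions of the supercooled Stefan problem. arXiv:2308.01935.

\bibitem{BFH} T.~Blore, D.~G.~M.~Flynn and B.~Hambly. Particle systems and the supercooled Stefan problem: long time behaviour and fluctuations. arXiv:2611.17200.

\bibitem{CIL} M.~G.~Crandall, H.~Ishii and P.-L.~Lions. User's guide to viscosity solutions of second order partial differential equations. \emph{Bull. Amer. Math. Soc.} 27, 1992.

\bibitem{CRS} C.~Cuchiero, S.~Rigger and S.~Svaluto-Ferro. Propagation of minimality in the supercooled Stefan problem. \emph{Ann. Appl. Probab.} 33, 2023.

\bibitem{DIRT} F.~Delarue, J.~Inglis, S.~Rubenthaler and E.~Tanr\'e. Particle systems with a singular mean-field self-excitation. Application to neuronal networks. \emph{Stochastic Process. Appl.} 125, 2015.

\bibitem{DNS} F.~Delarue, S.~Nadtochiy and M.~Shkolnikov. Global solutions to the supercooled Stefan problem with blow-ups: regularity and uniqueness. \emph{Probab. Math. Phys.} 3, 2022.

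\bibitem{DT} A.~Dembo and L.-C.~Tsai. Criticality of a randomly-driven front. \emph{Arch. Ration. Mech. Anal.} 233, 2019.

\bibitem{FS} Z.~Feinstein and A.~S{\o}jmark. Contagious McKean--Vlasov systems with heterogeneous impact and exposure. arXiv:2104.06776.

\bibitem{HLS} B.~Hambly, S.~Ledger and A.~S{\o}jmark. A McKean--Vlasov equation with positive feedback and blow-ups. \emph{Ann. Appl. Probab.} 29, 2019.

\bibitem{HPRRS} B.~Hambly, A.~Petronilia, C.~Reisinger, S.~Rigger and A.~S{\o}jmark. Contagious McKean--Vlasov problems with common noise: from smooth to singular feedback through hitting times. \emph{Electron. J. Probab.} 30, 2025.

\bibitem{LS20} S.~Ledger and A.~S{\o}jmark. Uniqueness for contagious McKean--Vlasov systems in the weak feedback regime. \emph{Bull. Lond. Math. Soc.} 52, 2020.

\bibitem{LS21} S.~Ledger and A.~S{\o}jmark. At the mercy of the common noise: blow-ups in a conditional McKean--Vlasov problem. \emph{Electron. J. Probab.} 26, 2021.

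\bibitem{LS24} S.~Ledger and A.~S{\o}jmark. The supercooled Stefan problem with transport noise: weak solutions and blow-up. arXiv:2409.20421.

\bibitem{LR} T.~Lindvall and L.~C.~G.~Rogers. Coupling of multidimensional diffusions by reflection. \emph{Ann. Probab.} 14, 1986.

\bibitem{Mun} S.~Munoz. Free boundary regularity and well-posedness of physical solutions to the supercooled Stefan problem. arXiv:2506.18741.

\bibitem{NS} S.~Nadtochiy and M.~Shkolnikov. Mean field systems on networks, with singular interaction through hitting times. \emph{Ann. Probab.} 48, 2020.

\bibitem{Whitt} W.~Whitt. \emph{Stochastic-Process Limits}. Springer, 2002.

\end{thebibliography}

\end{document}
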